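\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\prv}{\mathsf{prev}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\hd}{\mathsf{head}}
\newcommand{\fin}{\mathsf{end}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}

\begin{document}

\title{Undecidability of the finite basis property\\ for 2-limited words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm recognizes the finitely based monoids among the monoids $S(\{\bw\})$ such that every variable occurs in $\bw$ exactly twice. The problem is $\Sigma^0_2$-complete, and the bound two is best possible. It remains $\Sigma^0_2$-complete for direct products of two finitely based monoids of this kind. As an application, we show that no effective list of sufficient conditions in the style of Perkins accounts for all non-finitely based monoids in this class.
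\end{abstract}

\section{Introduction}

A monoid is {\em finitely based} (FB) when all its identities follow from finitely many of them, and {\em non-finitely based} (NFB) otherwise. Tarski asked whether this property of a finite algebra can be recognized by an algorithm, and McKenzie \cite{RM} proved that it cannot. Jackson \cite{MJ3} reports that a machine-generated proof of the same result for finite semigroups, verified in Lean, has recently been posted. We have not seen that proof and do not use it. Our subject is a much narrower class, which goes back to Perkins \cite{P}.

For a set $W$ of words over an alphabet $\mathfrak A$, the monoid $S(W)$ consists of the subwords (factors) of the words in $W$ and a zero. The product of two subwords is their concatenation if this is again such a subword, and is zero otherwise.

\begin{question}[M. Sapir, see \cite{SV}]\label{q}
Can one decide, given a finite set of words $W$, whether $S(W)$ is finitely based?
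\end{question}

A word $\bu$ is an {\em isoterm} for a monoid if the monoid satisfies no identity $\bu\approx\bv$ with $\bv\ne\bu$. O. Sapir \cite{OS1} developed a method for proving the non-finite basis property and obtained eleven sufficient conditions with it. The eight conditions in \cite[Theorem 4.4]{OS1} have the following form, where $I$ is a finite set of words and $\bU_n\approx\bV_n$ is a computable sequence of identities.

\smallskip
($\mathcal P$) A monoid is NFB whenever it satisfies all the identities $\bU_n\approx\bV_n$ and all words in $I$ are isoterms for it.
\smallskip

Seven of the eight involve only {\em 2-limited} words, that is, words in which each variable occurs at most twice. A variable that occurs once is called {\em linear}. Conditions of form ($\mathcal P$) have led to algorithms for single words with at most two non-linear variables \cite{OS2}, and for sets of 2-limited words in which each subword free of linear variables involves at most two variables \cite{OS3}. In \cite{OS3}, an example of Jackson \cite{MJ2} is taken as evidence that arbitrary sets of 2-limited words are difficult to classify.

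We show that this classification cannot be carried out. From a Turing machine $M$ we compute two words $\mathbf a$ and $\mathbf b$ with no common variables, in which every variable occurs exactly twice, such that (Theorem \ref{main}):
\begin{itemize}
\item $S(\{\mathbf a\})$ and $S(\{\mathbf b\})$ are FB;
\item $S(\{\mathbf a\})\times S(\{\mathbf b\})$ has the same identities as $S(\{\mathbf{ab}\})$, and it is FB if and only if $M$ accepts only finitely many inputs.
\end{itemize}
So Question \ref{q} has a negative answer already for single 2-limited words. This is the exact boundary, since $S(W)$ is FB if all variables are linear \cite[Theorem 3.2]{OS}. Examples of FB finite aperiodic monoids with an NFB direct product are given in \cite{JS,MJ} and \cite[Section 7]{OS1}; we obtain that this phenomenon is undecidable. We also obtain that no effective extension of the list in \cite{OS1} is complete for 2-limited words (Corollary \ref{list}).

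In Sections 2 and 3 we arrange that identities can change a word essentially only by toggling certain two-state subwords, called switches. In Section 4 we add isoterms that force neighboring switches to be toggled in a prescribed order. Switches that form a cycle must then be toggled all at once, and the cycles correspond to initial segments of a computation. Section 5 treats unbounded cycles and Section 6 treats bounded ones.

The last step in Section 5 is the familiar argument of \cite{P,OS1} that a short identity cannot cut a long word in many places. Interlocking of variables was used to study 2-limited words in \cite{MJ2}, and graphs were encoded in finite semigroups in \cite{JM}. Writing successive configurations in alternate directions is an idea from \cite{H}. The reduction is in the spirit of the undecidability of boundedness for Datalog \cite{GMSV}.

\section{Reduced words and switches}

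Substitutions are endomorphisms of $\mathfrak A^*$ and may erase variables. It is well known that this convention does not affect the finite basis property of a monoid. The {\em restriction} $\bu(Z)$ is obtained from $\bu$ by deleting all variables outside $Z$. Identities of monoids are preserved by restrictions. A {\em letter} of a word is an occurrence of a variable in it.

\begin{fact}\label{crit}
Let $W$ be a finite set containing a non-empty word.

(i) \cite[Lemma 3.3]{MJ} All words in $W$ are isoterms for a monoid $S$ if and only if $S(W)$ lies in the variety generated by $S$.

(ii) Let $t,t'$ be new variables. Then $S(W)$ satisfies $\bu\approx\bv$ if and only if $\bu$ and $\bv$ have the same variables and $\Theta(\bu)=\Theta(\bv)$ for each substitution $\Theta$ such that $\Theta(t\bu t')\in W$ or $\Theta(t\bv t')\in W$.
\end{fact}

Part (ii) is immediate from the definition of $S(W)$.

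Let $\bu$ be 2-limited. A variable that occurs twice is a {\em chord}; its two {\em ends} are its {\em opener} and its {\em closer}. Chords $x,y$ {\em cross} if $\bu(x,y)$ is $xyxy$ or $yxyx$. {\em Connected} sets of chords and {\em components} refer to this relation. The {\em span} of a set of chords is the shortest subword containing all their ends. If a component has a letter in the span of another component $C$, then it lies entirely between two consecutive letters of $C$.

A {\em ribbon} is a non-empty word with two disjoint occurrences in $\bu$. The maximal ribbons partition the chords. Distinct chords in a common ribbon are {\em twins}, and they remain twins in every restriction that contains them. Two chords are twins exactly when they cross and the subword between their openers equals the subword between their closers. Distinct words have distinct restrictions to some set of at most two variables. Hence, if two chords are not twins, this is visible in a restriction to them and at most two further variables.

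\begin{definition}
A connected set $C$ is {\em flat} if $\bu(C)=PP$, {\em token-shaped} if $\bu(C)=PQRPRQ$ with $P,Q,R$ non-empty, and {\em rough} otherwise. A {\em mark} is a token-shaped set of three chords. A {\em token} is a token-shaped component whose span contains no other letters; we identify it with its span. The {\em frame} of $\bu$ is obtained by deleting all tokens.

A word is {\em reduced} if it is 2-limited and has no flat component whose span contains, apart from the letters of that component, either nothing or exactly one token.
\end{definition}

\begin{fact}\label{rough}
(i) A connected set that contains a rough set is rough.

(ii) If the image of a token under a substitution is a non-empty subword of a reduced word, then it is a token.

(iii) Each chord of a rough component lies in a rough set of at most five chords.
\end{fact}

\begin{proof}
(i) Connected subsets of flat or token-shaped sets are flat or token-shaped.

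(ii) If one or two of $P,Q,R$ are erased, then the image of $PQRPRQ$ contains a square.

(iii) Pairwise crossing chords form a flat set. So the given chord lies in a connected set $B$ of three chords, two of which do not cross. Suppose that all connected sets of at most five chords containing $B$ are token-shaped. Then no chord is at distance two from $B$, so every other chord $x$ of the component crosses a member of $B$. It is therefore a twin of exactly one member of $B$ in $\bu(B\cup\{x\})$. This divides the component into three classes. The restrictions to $B$ and two more chords show that the classes are arranged as $PQRPRQ$, a contradiction.
\end{proof}

Let $\Sigma_0$ consist of the identities
\begin{equation}\label{burn}
x^3\approx x^4,\qquad x^3t\approx tx^3,\qquad xt_1xt_2x\approx x^3t_1t_2
\end{equation}
and the three identities $A\,pqrprq\,B\approx (xy)^3pqrprq$, where $AB=xyxy$ and $A,B$ are non-empty.

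\begin{lemma}\label{nf}
(i) If $W$ is a finite set of reduced words, then $S(W)$ satisfies $\Sigma_0$.

(ii) Modulo $\Sigma_0$, every word $\bu$ equals a word $z_1^3\cdots z_k^3\bu^\circ$, where $\bu^\circ$ is reduced and $z_1,\dots,z_k$ are distinct variables not in $\bu^\circ$. If $\bu$ is not reduced, one can take $k>0$.
\end{lemma}

\begin{proof}
(i) If the image of either side is a subword of a reduced word, then $x$ and $y$ are erased; for the last three identities use Fact \ref{rough}(ii). The two sides then have the same image.

(ii) Use \eqref{burn} to move all variables that occur more than twice to the front. If the rest is not reduced, one of the last three identities makes some of its variables occur three times. Repeat.
\end{proof}

\begin{definition}
A {\em switch} in a 2-limited word is a subword $s$ of one of the forms
\[
Y\,L\,T\,Y\,H\,L\quad(\text{state {\em in}}),\qquad Y\,L\,Y\,T\,H\,L\quad(\text{state {\em out}}).
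\]
Here $Y,L,H$ are non-empty, $T$ is a token, and each letter of $H$ is an end of a chord whose other end is outside $s$. These chords are the {\em legs} of $s$. To {\em toggle} $s$ is to change its state.
\end{definition}

\begin{fact}\label{sw}
Let $s$ be a switch as above.

(i) If $y,\ell,k$ occur in $Y,L,H$ respectively, then $\{y,\ell,k\}$ is rough. So $T$ is the only token in $s$, and both its neighbors are in the frame.

(ii) $Y$, $L$ and the three parts of $T$ are maximal ribbons, and $H$ is a product of maximal ribbons. Also, $Y$ is a maximal ribbon of the frame. So $T$ does not lie inside an occurrence of a ribbon of the frame.

(iii) Distinct switches do not overlap.

(iv) Toggling $s$ preserves the frame, the tokens, the maximal ribbons and the other switches.
\end{fact}

\begin{proof}
The restriction to $y,\ell,k$ is $y\ell yk\ell k$ or $ky\ell yk\ell$, which gives (i). For (ii), compare the neighbors of the two occurrences of each ribbon.

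For (iii), let the first letter $y'$ of a switch $s'$ lie in $s$. No closer of the frame lies between the ends of $y'$, while $s$ ends with such a closer. So both ends of $y'$ are in $s$, and $y'$ occurs in $YL$. Every chord of $YL$ except the first has the closer of the first between its ends. Thus $s$ and $s'$ begin with the same letter, and $s=s'$ by (ii).

Toggling does not change which chords cross, so (iv) follows from (i)--(iii).
\end{proof}

A restriction of a reduced word need not be reduced. The next lemma repairs this at a bounded cost.

\begin{lemma}\label{pad}
Let $\bu$ be reduced. Every set $Z$ of its variables is contained in a set $Z'$ with $|Z'|\le15|Z|$ such that $\bu(Z')$ is reduced and

(a) the tokens of $\bu(Z')$ are exactly the non-empty restrictions of the tokens of $\bu$;

(b) if a token of $\bu(Z')$ belongs to a switch of $\bu(Z')$, then it contains a variable from $Z$.
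\end{lemma}

\begin{proof}
For each chord $x\in Z$ we add variables according to its component $C$. If $C$ is rough, add a rough set of at most five chords containing $x$. If $C$ is a token, add a mark of $C$.

Otherwise, add the variables of the first and last letters of $C$, and also a mark of $C$ if $C$ is token-shaped. The span of $C$ contains letters not in $C$. If it contains a linear variable, add one. If it contains a rough component, add instead a rough set of at most five chords from that component. If it contains neither, then the innermost components in this span are tokens, because $\bu$ is reduced. There are three cases.
\begin{itemize}
\item $C$ is token-shaped. Add a mark of a token in its span.
\item $C$ is flat and its span contains at least two tokens. Add marks of two of them.
\item $C$ is flat and its span contains exactly one token $T$. The other components inside this span are nested around $T$. Since $\bu$ is reduced, there is at least one, and the innermost one $C'$ is token-shaped. Add marks of $T$ and $C'$ and the variables of the first and last letters of $C'$.
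\end{itemize}

In $\bu(Z')$, the chords from rough components of $\bu$ lie in rough components by Fact \ref{rough}(i). Each other component that meets $Z'$ restricts to a component of the same type. We have kept enough in its span to prevent it from violating reducedness or becoming a new token. So $\bu(Z')$ is reduced and (a) holds.

A token with no variable in $Z$ was added inside a span containing no rough component. Its neighbors in $\bu(Z')$ lie in that span. By Fact \ref{sw}(i) it belongs to no switch.
\end{proof}

We call $\bu(Z')$ a {\em padding} of $Z$.

\section{Identities that only toggle switches}

\begin{lemma}\label{rigid}
Let $W$ be a finite set of reduced words that contains, up to renaming, all reduced words without switches in at most $100$ variables. Suppose that $\bu$ is reduced and $S(W)$ satisfies $\bu\approx\bv$. Then $\bv$ is reduced and is obtained from $\bu$ by toggling some switches.
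\end{lemma}

\begin{proof}
Call a restriction of $\bu$ or $\bv$ {\em rigid} if it is reduced, has no switches and has at most $100$ variables. The words $\bu$ and $\bv$ agree on the variables of a rigid restriction.

Each variable of $\bu$ lies in a rigid restriction. For a frame variable take its padding, and for a variable in a token add a mark of that token. So every word equivalent to $\bu$ is 2-limited, and $\bv$ is reduced by Lemma \ref{nf}. The roles of $\bu$ and $\bv$ are now symmetric.

A padding of two frame variables of $\bu$ is rigid, and they lie in none of its tokens. By Fact \ref{rough}(ii) they lie in no token of $\bv$. Hence $\bu$ and $\bv$ have the same frame. Any two variables from tokens, together with marks of these tokens, also give a rigid restriction. Hence $\bu$ and $\bv$ have the same sequence of tokens.

Let $T$ be a token whose place in the frame is different in the two words. It suffices to show that $T$ belongs to a switch in both words, with the same $Y,L,H$. By symmetry, assume that $T$ is further to the right in $\bv$.

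\begin{claim}\label{three}
Let $y,\ell,k$ be frame variables. Suppose that the restriction of $\bu$ to them and a mark of $T$ has a switch with $Y=y$, $L=\ell$, $H=k$. Then in $\bv$ the token $T$ lies between the opener of $\ell$ and the end of $k$ that is in this switch.
\end{claim}

\begin{proof}
The corresponding restriction of $\bv$ is reduced. It must have a switch, since otherwise it is rigid and equals that of $\bu$. The frames $y\ell yk\ell k$ and $ky\ell yk\ell$ allow only one choice of $Y,L,H$.
\end{proof}

Take a variable of $T$, the frame letters next to $T$ in $\bu$, and any three further frame variables. Their padding in $\bu$ has at most $90$ variables and differs from the corresponding restriction of $\bv$. So it has a switch, whose token comes from $T$ by Lemma \ref{pad}(b). The token $T$ passes the frame letter that follows it in $\bu$, but by Claim \ref{three} it does not pass a letter of $H$. So this switch is in the state in.

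Thus, in the frame of $\bu$, the token $T$ stands between the opener of a chord $\ell$ and the closer of a chord $y$. In each of these paddings, $y$ is the first letter of $Y$ and $\ell$ is the last letter of $L$. Let $A$ be the subword of the frame from the opener of $y$ to the opener of $\ell$. Let $B$ be the subword from the closer of $y$ to the closer of $\ell$. In each padding, $A$ and $B$ become $YL$ and $YHL$. Since the three further variables were arbitrary, we conclude:
\begin{itemize}
\item each letter of $A$ opens a chord that closes in $B$, and the closers come in the same order as the openers;
\item $B$ has other letters, and each is an end of a chord whose other end is outside $AB$;
\item these other letters are consecutive in $B$.
\end{itemize}
So we can write $A=YL$ and $B=YHL$ with $Y,L,H$ non-empty. Fix $k$ in $H$.

By Claim \ref{three}, in $\bv$ the token $T$ lies between the first $L$ and $H$. Suppose it lies between two letters $y_1,y_2$ of the second $Y$. Then the restriction of $\bv$ to $y_1,y_2,\ell,k$ and a mark of $T$ is rigid by Fact \ref{sw}(ii), but differs from that of $\bu$. Hence in $\bv$ the token $T$ stands between $Y$ and $H$.

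Finally, suppose that another token $T'$ lies inside $AB$ in $\bu$ or in $\bv$. The restriction of that word to $y,\ell,k$ and marks of $T,T'$ is rigid, because a switch contains only one token. This is impossible, since $T$ passes the closer of $y$.
\end{proof}

\section{Sets of 2-limited words associated with a Turing machine}

Fix a Turing machine $M$. Take a machine that runs forever on a blank two-way tape, simulates $M$ on all inputs in parallel, and enters a special state $q_*$ once for each accepted input. Record its state in the scanned square. The content of a square at time $t+1$ is then a function of the contents of that square and its two neighbors at time $t$. Let $R_t$ list the squares $-t,\dots,t$ at time $t$, and consider the infinite word
\[
\#\,R_0\,\#\,\overleftarrow{R_1}\,\#\,R_2\,\#\,\overleftarrow{R_3}\,\#\cdots,
\]
where the arrow denotes reversal.

To each position $i\ge4$ we assign a position $p(i)$, which is {\em read} when position $i$ is written. If the $\#$ between rows $t$ and $t+1$ has position $j$, put
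\[
p(j+k)=j-\min(k,2t+2)\qquad(1\le k\le 2t+4).
\]
So $p$ runs backwards through row $t$ and then spends three steps on the $\#$ before it. The $k$-th symbol of row $t+1$ is determined by the parity of $t$ and the symbols read at steps $k-2,k-1,k$ of this pass. Here $\#$ and steps before the first count as blanks.

For $i\ge4$, let the {\em color} $\gamma_i$ record the symbol at position $i$, the parity of the current pass, the last two symbols read in it, and how many times $\#$ has been read in it. All possible records of this kind are called {\em ordinary} colors. An ordinary color is {\em accepting} if its symbol contains $q_*$. We add special colors $\gamma_1,\gamma_2,\gamma_3$ for the first three positions, and one more special color $\fin$. The construction gives the following.

\begin{fact}\label{hist}
From $M$ one can compute the finite set of colors, a map $\Phi$ from pairs of colors to ordinary colors, and a map $\alpha$ from colors to the formal symbols $\prv$, $\hd$, $\hd{\cdot}\prv$, such that

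(i) $\gamma_i=\Phi(\gamma_{i-1},\gamma_{p(i)})$ for $i\ge4$;

(ii) for $i\ge3$, the position $p(i+1)$ is $i-1$, $p(i)$ or $p(i)-1$ according as $\alpha(\gamma_i)$ is $\prv$, $\hd$ or $\hd{\cdot}\prv$, and $\alpha(\gamma_3)=\prv$;

(iii) $1\le p(i)\le i-2$, and $p$ takes each value at most three times;

(iv) $\gamma_i$ is accepting for infinitely many $i$ if and only if $M$ accepts infinitely many inputs.
\end{fact}

A {\em label} is a pair $(c,r)$ of a color $c$ and a {\em role} $r\in\{\prv,\nxt,\hd\}$. The labels $(c,\nxt)$ with $c\ne\fin$ are {\em forward}. The forward labels and $(\gamma_1,\prv)$ point to the right; all other labels point to the left. Choose $m\ge4$ and distinct permutations $\pi_\lambda$ of $\{1,\dots,m\}$, one for each label $\lambda$, such that
\[
\pi_\lambda(1)=m,\qquad \pi_\lambda(i+1)\ne\pi_\lambda(i)+1\quad(1\le i<m).
\]
This is possible for large $m$. Put $K=32m+8$.

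\begin{definition}
A {\em cell} in a 2-limited word $\bu$ is a pair $(y,\ell)$ with $\bu(y,\ell)=y\ell y\ell$. A {\em $\lambda$-link} of this cell is a set of $m$ chords whose restriction is
\[
z_1\cdots z_m\,z_{\pi_\lambda(1)}\cdots z_{\pi_\lambda(m)},
\]
such that each $z_i$ has a {\em near} end between the closers of $y$ and $\ell$, and a {\em far} end outside the span of the cell on the side to which $\lambda$ points.

The {\em delimiters} of the link are the closer of $\ell$ and the first far end if $\lambda$ is forward, and the last two far ends otherwise. Its {\em window} is the subword strictly between the delimiters. A cell {\em has color} $c$ if it has a $(c,r)$-link for some $r$.
\end{definition}

For each $z$ in a link, the set $\{y,\ell,z\}$ is rough. So a cell together with a link lies in the frame. No two of these $m+2$ chords are twins.

The {\em cells of a switch} $s$ are the pairs $(y,\ell)$ with $y$ in $Y$ and $\ell$ in $L$. They all have the same links, which consist of legs of $s$. The window of a link depends on the choice of cell only by letters of $L$. We speak of the links, windows and colors of $s$ accordingly. An {\em $r$-window} is the window of a link with role $r$. An {\em $r{\cdot}r'$-window} of $s$ is an $r'$-window of a cell that lies in an $r$-window of $s$. The {\em territory} of $s$ is the union of $s$ and the windows of its own links.

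\begin{definition}
A switch $s$ is {\em blocked} if one of the following holds.

(B1) A window of $s$ contains a linear variable.

(B2) A window of $s$ contains two marks, one entirely to the left of the other.

(B3) The territory of $s$ meets more than $K$ maximal ribbons that are not parts of tokens.

(B4) $s$ has two colors.

(B5) $s$ has an ordinary color $c$, a $\prv$-window of $s$ contains a cell of color $c'$, a $\hd$-window of $s$ contains a cell of color $c''$, and $c\ne\Phi(c',c'')$.

(B6) $s$ has a color $c$ that is ordinary or equals $\gamma_3$, and some $\nxt{\cdot}\hd$-window of $s$ fails to contain both delimiters of some $\alpha(c)$-window of $s$.
\end{definition}

\begin{definition}
A pair $(s,s')$ of distinct switches is an {\em edge} if there are colors $c,c'$ such that
\begin{itemize}
\item $s$ has a $(c,\nxt)$-link whose window contains a cell of $s'$;
\item $s'$ has a $(c',\prv)$-link whose window contains a cell of $s$;
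\item $s'$ has a $(c',\hd)$-link if $c'$ is ordinary;
\item $(c,c')$ has one of the forms $(\gamma_1,\gamma_2)$, $(\gamma_2,\gamma_3)$, $(\gamma_3,\text{ordinary})$, $(\text{ordinary},\text{ordinary})$, $(\text{accepting},\fin)$, $(\fin,\gamma_1)$.
\end{itemize}
The edge is {\em closing} if $(c,c')=(\fin,\gamma_1)$, and {\em forward} otherwise.
\end{definition}

Forward edges go to the right and closing edges go to the left. Toggling does not affect edges.

Over a fixed alphabet of $30K^2$ variables, define three finite sets of words.
\begin{itemize}
\item $W_0$ consists of the reduced words without switches.
\item $W_1$ consists of the reduced words that have exactly one switch, this switch being blocked.
\item $W_2$ consists of the 2-limited words with exactly two switches $s,s'$ such that $(s,s')$ is an edge, $s$ is out, $s'$ is in, $|Y|=|L|=1$ in both switches, and every variable occurs in $s$ or $s'$.
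\end{itemize}
A word in $W_2$ has no flat components, so it is reduced. Each of its switches lies in a window of the other, so each of its variables meets both territories.

Put $W=W_0\cup W_1\cup W_2$. Let $W_f$ be obtained from $W$ by keeping in $W_2$ only the words with a forward edge, and $W_c$ by keeping only those with a closing edge. Then $W=W_f\cup W_c$, and all three sets are computable from $M$. From now on, $W'$ denotes any one of $W,W_f,W_c$. Lemma \ref{rigid} applies to $W'$.

\begin{lemma}\label{cert}
If $\bu$ is reduced and $S(W')$ satisfies $\bu\approx\bv$, then no blocked switch of $\bu$ is toggled in $\bv$.
\end{lemma}

\begin{proof}
Let $s$ be blocked. It suffices to find a restriction of $\bu$ that belongs to $W_1$ up to renaming and whose switch is a restriction of $s$.

In case (B2), take the cell and link concerned, a mark of $T$, and the two marks in the window. In this restriction there are no flat components, and the two marks form adjacent tokens. By Fact \ref{sw}(i) neither of them is in a switch.

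In the other cases, start with one variable from each of $Y,L,H,T$. For (B1), (B4), (B5) or (B6), add the cells, links and linear variable that witness the condition. All these are frame variables, so a padding is as required by Lemma \ref{pad}(b).

For (B3), add $K+1$ frame chords that meet the territory and are pairwise not twins in $\bu$. For each of them that does not meet $s$, add a link whose window it meets. Consider each pair of these $K+1$ chords. If they are not twins in the frame, add at most two frame variables showing this. If they are twins in the frame, then some token lies between their openers or between their closers; add one variable of that token. We have chosen at most
\[
4+(K+1)(m+1)+(K+1)K\le2K^2
\]
variables. In their padding, (B3) still holds by Lemma \ref{pad}(a). The chosen tokens other than $T$ lie inside occurrences of ribbons of the frame. By Fact \ref{sw}(ii) and Lemma \ref{pad}(b), the restriction of $s$ is the only switch.
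\end{proof}

A substitution $\Theta$ {\em keeps} a switch if $\Theta(Y)$ and $\Theta(T)$ are both non-empty. If $\Theta(\bu)$ is 2-limited, then toggling a set of switches of $\bu$ changes $\Theta(\bu)$ exactly when $\Theta$ keeps one of them. We say that the variables of $\Theta(x)$ {\em come from} $x$.

\begin{lemma}\label{pull}
Let $\bu$ be 2-limited, let $\bw=\Theta(\bu)$ be reduced, and let $\Theta$ keep a switch $s$.

(i) $\Theta(s)$ is a switch in the same state as $s$. Each of its links comes from a link of $s$ with the same label.

(ii) If $\Theta$ also keeps $s'$ and $(\Theta(s),\Theta(s'))$ is an edge, then $(s,s')$ is an edge of the same kind.

(iii) Suppose that $s$ is not blocked. Then each variable that meets the territory of $\Theta(s)$ comes from a chord that meets the territory of $s$. A mark, or a cell with a link, in a window of $\Theta(s)$ comes from such an object in the corresponding window of $s$. Moreover, $\Theta(s)$ is not blocked.
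\end{lemma}

\begin{proof}
By Fact \ref{rough}(ii), $\Theta(T)$ is a token. If $\Theta(L)$ or $\Theta(H)$ were empty, $\bw$ would not be reduced. So $\Theta(s)$ is a switch.

Distinct variables that come from one chord are twins. Hence chords of $\bw$ that come from chords of $\bu$, and are pairwise not twins, come from distinct chords arranged in the same way. This applies to links, marks, and cells with links, and it proves (i).

A window of $\Theta(s)$ is contained in the image of the corresponding window of $s$ together with its delimiters. The delimiters are ends of chords that have their other ends in $s$. So a chord with both ends in the window of $\Theta(s)$ does not come from a delimiter. This gives (ii).

If $s$ is not blocked, its territory contains no linear variable, and the first two assertions of (iii) follow. They exclude (B1) for $\Theta(s)$, and they show that (B2), (B4) or (B5) for $\Theta(s)$ would imply the same condition for $s$. The same is true of (B6): a letter strictly between two delimiters in $\bu$ has its image strictly between their images. Finally, $\Theta$ erases each ribbon or maps it to a ribbon, and erases each token or maps it to a token. This excludes (B3).
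\end{proof}

\section{A sufficient condition under which a monoid is non-finitely based}

Let $\gamma_{n-1}$ be accepting, so that $n\ge5$. Put $c_i=\gamma_i$ for $i<n$ and $c_n=\fin$. We build a word with $n$ switches
\[
s_i=y_i\ell_iT_iy_iH_i\ell_i,
\]
where each $T_i$ is a mark. The switch $s_i$ is the {\em source} of the following links, each on its own variables:
\begin{itemize}
\item a $(c_i,\nxt)$-link with {\em target} $i+1$ modulo $n$;
\item a $(c_i,\prv)$-link with target $i-1$ modulo $n$;
\item for $4\le i<n$, a $(c_i,\hd)$-link with target $p(i)$.
\end{itemize}
The word $H_i$ lists their near ends link by link. The links pointing right come first and those pointing left come last. Within each group they are ordered by their targets.

Build a word $B_q$ by starting with $s_q$ and going through the non-forward links with target $q$, in increasing order of their sources. For each, write its first $m-1$ far ends at the beginning of the word built so far, and its last far end at the end. Finally, if $q>1$, append the far ends of the forward link with target $q$. Put
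\[
\bU_n=B_1B_2\cdots B_n,
\]
and obtain $\bV_n$ by toggling all the switches. These words have no flat components, so they are reduced.

\begin{lemma}\label{model}
The following hold in $\bU_n$ and in $\bV_n$.

(i) The links of $s_i$ are exactly those listed above.

(ii) The window of a link with target $q$ contains $s_q$. The only mark in this window is $T_q$, and the only cell in it that has a link is $(y_q,\ell_q)$.

(iii) No switch is blocked, and each pair $(s_i,s_{i+1})$ is an edge, with indices taken modulo $n$.
\end{lemma}

\begin{proof}
(i) Two listed links of $s_i$ on the same side have different targets. So each chord of one crosses each chord of the other. But in any link, $z_m$ crosses none of the other chords. Hence any link of $s_i$ lies in a listed one and coincides with it.

(ii) For a non-forward link, the chords with both ends in the window are $y_q$, $\ell_q$ and those of $T_q$. For a forward link there is one more: the chord $a$ in the $\prv$-link of $s_q$ whose far end follows $s_{q-1}$. Among these chords $a$ crosses only $\ell_q$, and $\{a,y_q,\ell_q\}$ is not a mark. The $\prv$-link is listed last in $H_q$, so fewer than $m$ letters lie between the closers of $a$ and $\ell_q$. Thus the cell $(a,\ell_q)$ has no link. The cells within $T_q$ have none either.

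(iii) The assertion on edges is clear. Conditions (B1), (B2), (B4) and (B5) fail by (i), (ii) and Fact \ref{hist}(i). A territory lies in at most four of the words $B_q$. Each $B_q$ involves at most three outgoing and five incoming links, hence at most $8m+2$ frame variables. So (B3) fails.

For $3\le i\le n-2$, the $\alpha(c_i)$-window and the $\nxt{\cdot}\hd$-window of $s_i$ belong to non-forward links with the same target $p(i+1)$. The first link has the smaller source, so its delimiters lie in the window of the second. The switch $s_{n-1}$ has no $\nxt{\cdot}\hd$-window. So (B6) fails.
\end{proof}

\begin{lemma}\label{valid}
The monoid $S(W)$ satisfies $\bU_n\approx\bV_n$. It satisfies no identity $\bU_n\approx\bv$ with $\bv\notin\{\bU_n,\bV_n\}$.
\end{lemma}

\begin{proof}
Suppose that $\Theta(\bU_n)\ne\Theta(\bV_n)$ and that $\bw\in W$ is $\Theta(t\bU_nt')$ or $\Theta(t\bV_nt')$. Then $\Theta$ keeps some $s_i$. By Lemmas \ref{pull} and \ref{model}, $\Theta(s_i)$ is a switch that is not blocked. So $\bw\in W_2$.

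The other switch of $\bw$ has a link and lies in a window of $\Theta(s_i)$. By Lemmas \ref{pull}(iii) and \ref{model}(ii), its cell and token come from those of a single switch $s_q$. Thus the two switches of $\bw$ are in the same state, contrary to the definition of $W_2$. The first assertion follows from Fact \ref{crit}(ii).

If $S(W)$ satisfies $\bU_n\approx\bv$, then $\bv$ is obtained by toggling switches, by Lemma \ref{rigid}. If some but not all are toggled, there is an index $i$ modulo $n$ such that $s_i$ is out and $s_{i+1}$ is in. Restrict $\bv$ to the cells and tokens of these two switches and the links that make them an edge. The result belongs to $W_2$ up to renaming, but differs from the restriction of $\bU_n$. This is a contradiction.
\end{proof}

\begin{theorem}\label{nfb}
Let $M$ accept infinitely many inputs. Let $S$ be a monoid such that

(i) every word in $W$ is an isoterm for $S$;

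(ii) $S$ satisfies $\bU_n\approx\bV_n$ whenever $\gamma_{n-1}$ is accepting.

Then $S$ is non-finitely based. In particular, $S(W)$ is non-finitely based.
\end{theorem}

\begin{proof}
Suppose that $S$ has a basis in which all words have length at most $k$. Choose $n>k+1$ with $\gamma_{n-1}$ accepting. All identities of $S$ hold in $S(W)$ by Fact \ref{crit}(i). By Lemma \ref{valid}, a derivation of $\bU_n\approx\bV_n$ must therefore contain a single step
\[
\bU_n=A\,\Theta(\bu)\,B,\qquad \bV_n=A\,\Theta(\bv)\,B,
\]
where $|\bu|\le k$ and $\bu,\bv$ have the same variables. The words $A$, $B$ and the images of the letters of $\bu$ cut $\bU_n$ into at most $k+2$ pieces. Each piece is a subword of $\bV_n$, and some piece contains a whole switch $s_i$. But $\bV_n$ does not contain $s_i$ in the state in.
\end{proof}

\section{A sufficient condition under which $S(W)$ is finitely based}

We first show that a short identity suffices to toggle a bounded number of switches.

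\begin{lemma}\label{short}
Let $\bu$ be reduced, and let $\bu\approx\bv$ be an identity of $S(W')$ in which $d\ge1$ switches are toggled. Then it is a substitution instance of an identity of $S(W')$ whose sides have length at most $100Kd$.
\end{lemma}

\begin{proof}
By Lemmas \ref{rigid} and \ref{cert}, the toggled switches are blocked in neither word. Let $s$ be one of them. Its territory meets at most $K$ maximal ribbons outside tokens, and all delimiters of its windows lie in these ribbons. A token in a window lies in a gap between two consecutive occurrences of these ribbons. This gap is contained in the window, so it contains only one token by (B2). There are at most $2K$ such gaps. Hence the territory meets at most $K+3(2K+1)\le10K$ maximal ribbons in all.

The words $\bu$ and $\bv$ have the same maximal ribbons by Fact \ref{sw}(iv). Select those that meet the territory of a toggled switch in $\bu$ or in $\bv$. Shrink each selected ribbon to one of its variables. Replace each maximal subword of unselected letters by a new linear variable. This turns $\bu$ and $\bv$ into words $\bu'$ and $\bv'$ of length at most $100Kd$. By Fact \ref{sw}(ii), the $d$ switches survive, $\bv'$ is obtained from $\bu'$ by toggling them, and $\bu\approx\bv$ is an instance of $\bu'\approx\bv'$.

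Deleting the linear variables from $\bu'$ gives a restriction of $\bu$. So the cells, links and marks of $\bu'$ are present in $\bu$. Everything in the territories of the $d$ switches was selected. Thus their territories in $\bu'$ contain no linear variables, and the tokens of $\bu$ in them remain tokens. It follows that these switches are not blocked in $\bu'$. The same holds in $\bv'$.

Suppose that $S(W')$ does not satisfy $\bu'\approx\bv'$. By symmetry, there is a substitution $\Theta$ with $\bw=\Theta(t\bu't')\in W'$ and $\Theta(\bu')\ne\Theta(\bv')$. It keeps one of the $d$ switches, say $s$. By Lemma \ref{pull}, $\Theta(s)$ is not blocked, so $\bw\in W_2$. Then every variable of $\bw$ meets the territory of $\Theta(s)$, and hence comes from a chord. So $\Theta$ erases all linear variables of $t\bu't'$.

Let $\Theta'$ agree with $\Theta$ on the chords of $\bu'$ and erase all other variables. Then $\Theta'(\bu)=\bw\in W'$ and $\Theta'(\bv)=\Theta(\bv')\ne\bw$. This contradicts the identity $\bu\approx\bv$.
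\end{proof}

\begin{lemma}\label{cycle}
Let $C$ be a set of $n>1$ switches of a 2-limited word, none of them blocked. If $C$ is strongly connected by the edges between its members, then $\gamma_{n-1}$ is accepting.
\end{lemma}

\begin{proof}
By (B4), each switch in $C$ has exactly one color. If $(s,s')$ is a forward edge in $C$, then a window of $s$ extends from the end of $s$ to beyond the token of $s'$. By (B2), the tokens of $s$ and $s'$ are consecutive among all tokens of the word. So a switch of color other than $\gamma_1$ has exactly one incoming edge in $C$, and that edge is forward.

The rightmost switch in $C$ has an outgoing edge, which must be closing. So it has color $\fin$. Follow the incoming edges back from it until the color $\gamma_1$ is first reached. We obtain switches $s_1,\dots,s_k$ with consecutive tokens, where $s_k$ is the rightmost switch. None of $s_1,\dots,s_{k-1}$ has color $\fin$, since each begins a forward edge. An edge of $C$ into $s_1$ is closing, so it begins at a switch of color $\fin$ to the right of $s_1$. This switch can only be $s_k$. Thus no edge enters $\{s_1,\dots,s_k\}$ from the rest of $C$, and $k=n$.

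By the definition of edges, $s_1,s_2,s_3$ have colors $\gamma_1,\gamma_2,\gamma_3$. The switches $s_4,\dots,s_{n-1}$ have ordinary colors and $\hd$-links, and the color of $s_{n-1}$ is accepting. We prove by induction that, for $4\le i<n$, the switch $s_i$ has color $\gamma_i$ and each of its $\hd$-windows contains a cell of $s_{p(i)}$.

Let $3\le i\le n-2$, and assume the assertion for all indices up to $i$. Then some $\alpha(\gamma_i)$-window of $s_i$ contains a cell of $s_{p(i+1)}$. Indeed, by Fact \ref{hist}(ii):
\begin{itemize}
\item for $\alpha(\gamma_i)=\prv$, this follows from the edge $(s_{i-1},s_i)$;
\item for $\alpha(\gamma_i)=\hd$, it follows from the induction hypothesis;
\item for $\alpha(\gamma_i)=\hd{\cdot}\prv$, it follows from the induction hypothesis and the edge $(s_{p(i)-1},s_{p(i)})$.
\end{itemize}
Each $\hd$-window of $s_{i+1}$ is a $\nxt{\cdot}\hd$-window of $s_i$. Since (B6) fails for $s_i$, that window contains a cell of $s_{p(i+1)}$. Since (B5) fails for $s_{i+1}$, its color is $\Phi(\gamma_i,\gamma_{p(i+1)})=\gamma_{i+1}$. This completes the induction. So $\gamma_{n-1}$ is the accepting color of $s_{n-1}$.
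\end{proof}

\begin{theorem}\label{fb}
The monoids $S(W_f)$ and $S(W_c)$ are finitely based. If $M$ accepts only finitely many inputs, then $S(W)$ is finitely based.
\end{theorem}

\begin{proof}
Call an edge {\em active} for $W'$ if it is forward and $W'\ne W_c$, or closing and $W'\ne W_f$. In each of the three cases there is a number $b$ that bounds the size of any set of unblocked switches strongly connected by active edges. For $W_f$ and $W_c$ take $b=1$, since all active edges go in one direction. For $W$ use Lemma \ref{cycle} and Fact \ref{hist}(iv).

We show that $\Sigma_0$ and the identities of $S(W')$ with sides of length at most $100Kb$ form a basis. Up to renaming, this set is finite.

Take an identity of $S(W')$ and bring both sides to the form in Lemma \ref{nf}(ii). Deleting the cubed variables of one side gives an identity with a reduced side. By Lemma \ref{rigid}, the other side of that identity has no cubes. So the two sides have the same cubed variables, and we may delete them. It remains to derive an identity $\bu\approx\bv$ in which $\bu$ is reduced. Here $\bv$ is obtained by toggling a set $D$ of unblocked switches.

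For $E\subseteq D$, let $\bu_E$ be obtained from $\bu$ by toggling the switches in $E$. For $s,s'\in D$, draw an {\em arc} from $s$ to $s'$ in two cases:
\begin{itemize}
\item both have the state in in $\bu$, and $(s,s')$ is an active edge;
\item both have the state out in $\bu$, and $(s',s)$ is an active edge.
\end{itemize}

\begin{claim}\label{closed}
If no arc leaves $E$, then $S(W')$ satisfies $\bu\approx\bu_E$.
\end{claim}

\begin{proof}
Suppose that $\Theta(\bu)\ne\Theta(\bu_E)$ and that $\Theta(t\bu t')$ or $\Theta(t\bu_Et')$ lies in $W'$. Then $\Theta$ keeps some $s\in E$, so $\Theta(\bu)\ne\Theta(\bv)$. Since $\bu\approx\bv$ holds, neither $\Theta(t\bu t')$ nor $\Theta(t\bv t')$ lies in $W'$. Therefore $\bw=\Theta(t\bu_Et')\in W'$ and $\Theta(\bu_E)\ne\Theta(\bv)$. So $\Theta$ also keeps some $s'\in D\setminus E$.

Now $\bw$ has two switches, so it belongs to $W_2$, and its switches are the images of $s$ and $s'$. Their states in $\bw$ differ, so $s$ and $s'$ have the same state in $\bu$. If that state is in, then the image of $s$ is out, and $(s,s')$ is an active edge by Lemma \ref{pull}(ii). If it is out, then $(s',s)$ is an active edge. In both cases an arc leaves $E$.
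\end{proof}

Arcs join only switches that have the same state in $\bu$. So each strong component of the graph of arcs is strongly connected by active edges, and has at most $b$ members. Adding strong components one at a time in a suitable order, we obtain a chain
\[
\varnothing=E_0\subset E_1\subset\dots\subset E_r=D
\]
such that no arc leaves any $E_j$ and $|E_{j+1}\setminus E_j|\le b$. By Claim \ref{closed}, each identity $\bu_{E_j}\approx\bu_{E_{j+1}}$ holds in $S(W')$. Its sides are reduced by Lemma \ref{rigid}. By Lemma \ref{short}, it is an instance of an identity in our basis.
\end{proof}

\section{Direct products of finitely based monoids and undecidability}

We now pass from sets of words to single words without linear variables. The word
\[
\mathbf z=z_1z_2z_1z_3z_2z_4z_3\cdots z_{K+1}z_Kz_{K+1}
\]
is a rough component with $K+1$ chords and no twins. Given a finite list of 2-limited words, rename their variables so that no two words share one. Replace each linear variable by a copy of $\mathbf z$ in new variables, and concatenate the resulting words. We call the result a {\em fusion} of the list.

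\begin{lemma}\label{fuse}
Let $\bw$ be a fusion of a list of all words in $W'$, possibly with repetitions. Then $S(\{\bw\})$ and $S(W')$ satisfy the same identities.
\end{lemma}

\begin{proof}
Each word in $W'$ is mapped onto a subword of $\bw$ by a substitution that is injective on the words in its variables. So it is an isoterm for $S(\{\bw\})$.

Conversely, $\bw$ is reduced, and its tokens are those of the listed words. The copies of $\mathbf z$ contain no tokens, and no switch contains such a copy. So the switches of $\bw$ are also those of the listed words. A switch from a word in $W_1$ is still blocked, because (B1) turns into (B3) and the other conditions persist. A word in $W_2$ has no linear variables, so it appears in $\bw$ as a subword that is an isoterm for $S(W')$. By Lemmas \ref{rigid} and \ref{cert}, $\bw$ is an isoterm for $S(W')$. Now apply Fact \ref{crit}(i) in both directions.
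\end{proof}

\begin{theorem}\label{main}
There is an algorithm that, given a Turing machine $M$, produces words $\mathbf a$ and $\mathbf b$ with no common variables, in which every variable occurs exactly twice, such that

(i) $S(\{\mathbf a\})$ and $S(\{\mathbf b\})$ are finitely based;

(ii) $S(\{\mathbf a\})\times S(\{\mathbf b\})$ and $S(\{\mathbf{ab}\})$ satisfy the same identities;

(iii) the monoids in (ii) are finitely based if and only if $M$ accepts only finitely many inputs.
\end{theorem}

\begin{proof}
Let $\mathbf a$ and $\mathbf b$ be fusions of $W_f$ and $W_c$ with no common variables. Then $\mathbf{ab}$ is a fusion of a list of all words in $W$. By Fact \ref{crit}(ii), an identity holds in $S(W)$ exactly when it holds in both $S(W_f)$ and $S(W_c)$. The assertions follow from Lemma \ref{fuse} and Theorems \ref{nfb} and \ref{fb}.
\end{proof}

\begin{cor}\label{sigma}
Each of the following problems is $\Sigma^0_2$-complete, and hence undecidable.

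(i) Given a finite set $V$ of 2-limited words, is $S(V)$ finitely based?

(ii) Given a word $\bw$ in which every variable occurs exactly twice, is $S(\{\bw\})$ finitely based?

(iii) Given two such words $\mathbf a,\mathbf b$, is $S(\{\mathbf a\})\times S(\{\mathbf b\})$ finitely based?

Problem (iii) remains $\Sigma^0_2$-hard under the promise that both factors are finitely based.
\end{cor}

\begin{proof}
The set of machines that accept only finitely many inputs is $\Sigma^0_2$-complete \cite[Chapter IV]{So}. So hardness follows from Theorem \ref{main}.

All the monoids in question satisfy \eqref{burn}. Modulo \eqref{burn}, each word in $n$ variables equals a word of length at most $3n$. This gives a computable bound on the order of an $n$-generated monoid satisfying \eqref{burn}. Hence one can decide whether an identity follows from a given finite set of identities that includes \eqref{burn}. A monoid $S$ in question is FB exactly when there is such a finite set, true in $S$, from which every identity true in $S$ follows. This is a $\Sigma^0_2$ condition.
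\end{proof}

\begin{cor}\label{list}
Consider any computably enumerable list of true statements of form ($\mathcal P$). There is a word $\bw$, in which every variable occurs exactly twice, such that $S(\{\bw\})$ is non-finitely based but satisfies the hypothesis of no statement in the list.
\end{cor}

\begin{proof}
The hypothesis of each statement is a $\Pi^0_1$ condition on $\bw$, uniformly in the statement. So the words covered by the list form a $\Sigma^0_2$ set. The words $\bw$ for which $S(\{\bw\})$ is NFB form a $\Pi^0_2$-complete set by Corollary \ref{sigma}, and such a set is not $\Sigma^0_2$.
\end{proof}

Our words involve many variables, and this is unavoidable: there are only finitely many 2-limited words over a fixed finite alphabet. We do not know the answer to Question \ref{q} for finite sets of words over a two-letter alphabet, with no bound on the number of occurrences.

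\end{document}
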